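\documentclass[secthm]{elsart}
\usepackage{amssymb}
\usepackage{amsmath}

\def\op{\operatorname}
\def\fq{\mathbb{F}_q}
\def\kb{\overline{k}}
\def\pr#1{\mathbb P^{#1}}
\def\Q{\mathbb{Q}}
\def\oo{\mathcal O}
\def\aa{\mathcal A}
\def\cg{\mathcal G}
\def\ii{\mathcal I}
\def\kk{\mathcal K}
\def\mm{\mathcal M}
\def\m{\mathfrak m}
\def\cl{\mathfrak a}
\def\ex{\mathbf E}
\def\one{\mathbf 1}
\def\pic{\op{Pic}}
\def\Zt{\op{Z}}
\def\al{\alpha}
\def\ga{\gamma}
\def\lra{\longrightarrow}
\def\fin{\hfill{$\Box$}}

\begin{document}
\begin{frontmatter}

\title{The secondary term in the Bertini theorem over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth projective variety $X$ of dimension $N\ge2$ over a fixed finite field $k=\fq$, we compute an asymptotic expansion, to any exponential order, of the probability that a hypersurface section of degree $d$ is smooth. Its terms are indexed by the curves of $X$. The first correction to Poonen's limit is an explicit sum over the smooth plane cubics of $X$. For $X=\pr{N}$ the exact rate of convergence is $q^{-(6N+3)d/4}$.
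\end{abstract}

\end{frontmatter}

\section*{Introduction}
Many counting problems over a finite field are answered, in a first approximation, by a special value of a zeta function. The second approximation is often more revealing, since it singles out the configurations that are responsible for the deviation. The count of smooth hypersurfaces is a basic instance.

Let $X\subseteq\pr{M}$ be a smooth projective variety of pure dimension $N$ over $k=\fq$. Denote by $\pi_d(X)$ the proportion of forms $f$ of degree $d$ over $k$ such that $X\cap\{f=0\}$ is smooth of dimension $N-1$. The Bertini theorem of Poonen \cite{poo} states that
$$
\lim_{d\to\infty}\pi_d(X)=\zeta_X(N+1)^{-1}.
$$

The purpose of this paper is to determine the error term of this theorem, when the field is fixed and $d$ grows.

Explicit bounds for the error were given in \cite{bdfl} for plane curves and in \cite{bk} in general; they decay like a negative power of $d$. A stronger kind of convergence is expected on general grounds \cite{bdh}. However, we know of no earlier determination of the true order of the error, even for the projective plane. More is known about the analogue of Poonen's theorem in the Grothendieck ring of varieties, due to Vakil and Wood \cite{vw}. The work closest to ours is that of Banerjee \cite{ban}. By means of a Cayley--Bacharach theorem, he found that the motivic error term for $\pr{N}$ comes from points lying on plane cubics, and he related it to the moduli space of elliptic curves. Both the role of the cubics and the use of Cayley--Bacharach sets in this question are due to him. Estimates in the Grothendieck ring correspond to letting $q$ grow, and they do not bound the error over a given field.

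Two examples show what is at stake. A smooth hypersurface of $\pr1$ is a rational $d$-set, that is, a Galois-stable set of $d$ points. There are $q^d-q^{d-2}$ of them for $d\ge3$ \cite[Sec. 1]{mn}, so the error is zero. For $\pr2$ we shall see that the error has order $q^{-15d/4}$, over every finite field. If $q$ is prime and $d$ is odd, its main part is a combination of traces of the Hecke operator $T_q$ on cusp forms of weight close to $3d/2$.

Our main result holds for any $X$ with $N\ge2$. We attach to each curve $C\subseteq X$ a number $\delta_d(C)$, which depends only on the behaviour of $f$ along $C$, and we prove that for every $e\ge0$ (Theorem \ref{texp})
\begin{equation}\label{main}
\pi_d(X)\,\zeta_X(N+1)=\sum_{\deg C\le e}\delta_d(C)+O\left(d^c\,q^{-(2N+1)(e+1)d/4}\right).
\end{equation}
The empty curve contributes $1$, and the curves of degree one or two contribute nothing. The first correction comes from the smooth plane cubics $E\subseteq X$ (Theorem \ref{tsec}):
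\begin{equation}\label{main2}
\pi_d(X)\,\zeta_X(N+1)=1+\sum_{E\subseteq X}\Delta_d(E)+O\left(d^c\,q^{-3(N+1)d/2}\right),
\end{equation}
for certain explicit numbers $\Delta_d(E)=O(d\,q^{-(6N+3)d/4})$. For $X=\pr{N}$ the exponent $(6N+3)/4$ is sharp (Theorem \ref{tsharp}).

The method has a parallel in the enumeration of orbits of rational $n$-sets by Mart\'i and Nart \cite{mn}. They cut the ambient space along a finite poset of special subvarieties. The generating function of the rational $n$-sets then splits into factors given by the zeta functions of the strata, and these are separated by M\"obius inversion. We do the same with $n$-sets counted with a sign, as they occur in the sieve for singular points. The place of their invariant linear subvarieties is taken by the curves of bounded degree, of which there are only finitely many over $k$.

Section \ref{secu} deals with signed counts of rational $n$-sets, in particular inside a divisor class of a curve. In section \ref{secdos} we show that, up to an error $q^{-Ad}$ with $A$ arbitrary, the whole deviation from Poonen's limit takes place on one fixed curve. In section \ref{sectres} we bound $\delta_d(C)$, and in section \ref{secquatre} we prove (\ref{main}) and (\ref{main2}). Section \ref{seccinc} is devoted to projective spaces; there we also count the orbits of smooth hypersurfaces under the linear group.

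\noindent{\bf Conventions and notation. }The field $k$ has characteristic $p$ and algebraic closure $\kb$. We assume $N\ge2$ and we write $s=N+1$. For a variety $W$ over $k$ we denote by $\Zt(W,x)$ its zeta function, and $\zeta_W(s)=\Zt(W,q^{-s})$. A {\it curve} is a reduced closed subscheme of $\pr{M}$ of pure dimension one, defined over $k$; it may be reducible or empty. Its {\it components} are taken over $k$, and its {\it geometric components} over $\kb$.

The form $f$ is chosen uniformly in the space $R_d$ of forms of degree $d$ over $k$, and $\ex$ denotes the expected value. We say that $f$ is {\it singular} at a point $P$ of $X$ if its local equation on $X$ lies in $\m_P^2$. The degree $d$ is always large enough. Implied constants, and the constant $c$, may depend on $X$, on the field and on the curves and parameters that have been fixed, but never on $d$. The value of $c$ may change from line to line.

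\section{Rational $n$-sets counted with a sign}\label{secu}
A {\it rational $n$-set} of a quasiprojective variety $W$ is a Galois-stable subset $S\subseteq W(\kb)$ with $|S|=n$. It is a union of distinct closed points.

\begin{defn}
The sign of a rational set $S$ is $\mu(S):=(-1)^j$, where $j$ is the number of closed points in $S$.
\end{defn}

The Euler product of the zeta function gives
\begin{equation}\label{egen}
\sum_{S\subseteq W}x^{|S|}=\frac{\Zt(W,x)}{\Zt(W,x^2)},\qquad \sum_{S\subseteq W}\mu(S)\,x^{|S|}=\frac1{\Zt(W,x)}.
\end{equation}
The first identity is taken from \cite[Sec. 1]{mn}. It shows that $X$ has $O(q^{(N+1/2)n})$ rational $n$-sets. Both series are multiplicative under a partition of $W$ into subvarieties.

\subsection{Rational $n$-sets in a divisor class}
Let $C$ be a curve, and let $U$ be the set of points of one of its components that are smooth on $C$. A rational set $S\subseteq U$ is a Cartier divisor of $C$. For $\cl\in\pic(C)$ we put
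$$
m_U(n,\cl):=\sum\mu(S),
$$
the sum running over the rational $n$-sets of $U$ with class $\cl$.

\begin{prop}\label{pclass}
The rational $n$-sets of $U$ fall into a bounded number of classes, and
$$
m_U(n,\cl)=O\left((n+1)^c\,q^{\theta n}\right),\qquad \theta=1/2.
$$
If $\deg C\le3$ and $C$ is not a smooth plane cubic, this holds with $\theta=0$.
\end{prop}
\begin{pf}
Let $J\subseteq\pic(C)$ be the finite group of classes of degree zero on each geometric component. The geometric components of $U$ are conjugate, so all rational $n$-sets of $U$ have the same multidegree, and their classes lie in one coset of $J$. Extend each character of $J$ to a unitary character $\chi$ of $\pic(C)$. For $\cl$ in that coset, $m_U(n,\cl)$ is the coefficient of $x^n$ in
\begin{equation}\label{echar}
\frac1{|J|}\sum_{\chi}\frac{\chi(\cl)^{-1}}{L_U(\chi,x)},\qquad L_U(\chi,x):=\prod_{P\in U}\left(1-\chi(P)x^{\deg P}\right)^{-1}.
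\end{equation}

Let $\widetilde U$ be the smooth completion of $U$, and let $\mathfrak c$ be the divisor cut on $\widetilde U$ by the conductor of the normalization of $C$. Take a function on $\widetilde U$ congruent to $1$ modulo $\mathfrak c$, and extend it by $1$ to the other components. It is a unit at the singular points of $C$, so its divisor is trivial in $\pic(C)$. Hence $\chi$ induces a ray class character, of conductor $\mathfrak f\le\mathfrak c$. The series $L_U(\chi,x)$ is the complete $L$-function of this character, multiplied by finitely many factors $1-\epsilon x^j$ with $|\epsilon|=1$.

By Weil's theorem \cite[Chap. 9]{ros}, the zeros of the complete $L$-function lie on $|x|=q^{-1/2}$. Their number per geometric component is $2g-2+\deg\mathfrak f$ if the character is nontrivial in degree zero, and $2g$ otherwise; here the genus $g$ and the degree are taken on one geometric component. Thus, the poles of (\ref{echar}) lie on the circles $|x|=q^{-1/2}$ and $|x|=1$. This proves the first bound.

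For the second one it suffices to see that $g=0$ and $\deg\mathfrak c\le2$, so that the first circle carries no pole. If $C$ is geometrically irreducible, it is a smooth rational curve or a singular plane cubic, and the claim is clear. Otherwise the geometric components are lines and smooth conics, and $\mathfrak c$ is the intersection of each one with the union of the others. This is the intersection of a line with a curve cut out by quadrics, so it has length at most $2$.\fin
\end{pf}

\subsection{Explicit formulas for curves of low degree}
For a smooth plane cubic $E$, with Frobenius eigenvalues $\al,\,\overline\al$, we write
$$
u_j(E):=\sum_{i=0}^j\al^i\,\overline\al^{\,j-i},\qquad P_E(x):=(1-\al x)(1-\overline\al x),
$$
so that $1/P_E(x)=\sum_ju_j(E)x^j$ and $|u_j(E)|\le(j+1)q^{j/2}$.

\begin{prop}\label{plow}
(1) If $\deg C\le2$, all rational $n$-sets of $U$ have the same class, and $1/\Zt(U,x)$ is a polynomial. If $U$ is complete, this polynomial vanishes at $x=1$.

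(2) If $C=E$ is a smooth plane cubic, then $m_E(n,\cl)=-u_{n-1}(E)$ for every class $\cl$ of degree $n\ge1$.
\end{prop}
\begin{pf}
In the first case $J=0$, and $U$ is a projective or affine line over $k$ or over its quadratic extension. In the second case $|J|=|E(k)|$, and $L_E(\chi,x)=1$ whenever $\chi$ is nontrivial on $J$. The remaining term of (\ref{echar}) is given by
$$
\frac1{\Zt(E,x)}=\frac{(1-x)(1-qx)}{P_E(x)}=1-\frac{|E(k)|\,x}{P_E(x)}.
$$\fin
\end{pf}

\section{Reduction to a curve}\label{secdos}
\begin{defn}
For a closed subvariety $W\subseteq X$, let $\pi_d(W)$ be the probability that $f$ is singular at no point of $W$. We put $\rho_d(W):=\pi_d(W)\,\zeta_W(s)$; in particular, $\rho_d(\emptyset)=1$.
\end{defn}

This section contains the proof of the following statement.

\begin{thm}\label{tred}
For each positive integer $A$ there is a curve $Y\subseteq X$, containing all curves of $X$ of degree at most $A$, such that
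$$
\rho_d(X)=\rho_d(Y)+O(q^{-Ad}).
$$
\end{thm}

We first need a lower bound for Hilbert functions. For a finite set $S\subseteq\pr{M}(\kb)$, let $h_S(t)$ be the number of independent conditions that $S$ imposes on forms of degree $t$. After choosing coordinates for the points, a {\it relation of degree $t$} on $S$ is a family of scalars $\lambda_P$ such that $\sum_P\lambda_PF(P)=0$ for all forms $F$ of degree $t$ over $\kb$.

The next two results are of Cayley--Bacharach type. Sharper statements of this kind are known \cite{ep,bgm,ban}. We prove the version that we need, which keeps track of the ground field and does not restrict the size of the set.

\begin{lem}\label{lplane}
Let $K$ be a positive integer and let $t$ be large with respect to $K$. Suppose that a finite set $S\subseteq\pr2(\kb)$ has a relation of degree $t$ with all $\lambda_P\ne0$, and that $h_S(t)\le Kt$. Then some nonzero form of degree $5K$ vanishes on $S$.
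\end{lem}
\begin{pf}
Let $v=\lfloor t/2\rfloor$. The space of forms of degree $v$ vanishing on $S$ has codimension at most $Kt$, so it is not zero. Let $G$ be the greatest common divisor of these forms, and $g=\deg G$. The multiples of $G$ have codimension $g(2v-g+3)/2\ge gv/2$ in degree $v$. Hence $g\le 2Kt/v\le5K$, and in particular $g<v$.

Let $S'$ be the set of points of $S$ where $G\ne0$. After dividing by $G$ we find two coprime forms of degree $v-g$ vanishing on $S'$. Their complete intersection imposes independent conditions in every degree $\ge2(v-g)-2$, so $S'$ has no nonzero relation of degree $t-g$. But the scalars $\lambda_PG(P)$ form such a relation unless $S'=\emptyset$. Thus, $G$ vanishes on $S$.\fin
\end{pf}

There are finitely many curves of degree at most $e$ in $\pr{M}$, because $k$ is finite. We denote their union by $Y_e$.

\begin{prop}\label{philb}
Let $K$ be a positive integer and $e\ge(5K)^M$. If $t$ is large, every rational set $S$ disjoint from $Y_e$ satisfies
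$$
h_S(t)\ge\min\{|S|,\,Kt\}.
$$
\end{prop}
\begin{pf}
Suppose that the inequality fails. Then $S$ has nonzero relations of degree $t$. The union $S_0$ of their supports is a rational set, and it is the support of a general relation. We have $h_{S_0}(t)\le Kt$. Also $|S_0|\ge t+2$, since any $t+1$ points impose independent conditions in degree $t$.

Let $B$ be the common zero locus of the forms of degree $5K$ vanishing on $S_0$. It is defined over $k$, and we claim that $\dim B\le1$. Suppose that $B$ contains an irreducible variety $T$ over $\kb$ of dimension at least two. A general linear projection to $\pr2$ is defined and injective on $S_0$, and dominant on $T$. The image of $S_0$ satisfies the hypotheses of Lemma \ref{lplane}. The form provided by the lemma pulls back to a form of degree $5K$ that vanishes on $S_0$ but not on $T$, which is a contradiction.

By B\'ezout's theorem \cite[Ex. 12.3.1]{ful}, the degrees of the geometric components of $B$ add up to at most $(5K)^M$. For $t\ge(5K)^M$ the points of $S_0$ cannot all be isolated in $B$. Hence $S_0$ meets the one-dimensional part of $B$, which is a curve contained in $Y_e$. This contradicts the hypothesis.\fin
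\end{pf}

For the rest of the section we fix
$$
K=13Ap,\quad e=(5K)^M,\quad m=2Ad,\quad W=X\cap Y_e,\quad V=X\setminus W.
$$
For a rational set $S\subseteq X$ we denote by $2S$ the subscheme of $X$ with ideal $\prod_{P\in S}\m_P^2$; it has length $s|S|$. We write $\one_S$ for the indicator function of the event that $f$ is singular at all points of $S$.

\begin{lem}\label{lmed}
Let $S\subseteq V$ be a rational set with $|S|\le2m$. The event $\one_S=1$ has probability $q^{-s|S|}$, and it is independent of the event that $f$ has no singular point on $W$.
\end{lem}
\begin{pf}
It suffices to show that the forms of degree $d$ that are singular along $W$ map onto $H^0(\oo_{2S}(d))$. We may check this over $\kb$.

Let $t=\lfloor d/3\rfloor$, so that $Kt\ge2m$. By Proposition \ref{philb}, for each $P\in S$ there is a form $F_P$ of degree $t$ vanishing on $S\setminus\{P\}$ but not at $P$. There is also a form $G_P$ of bounded degree vanishing on $Y_e$ but not at $P$. The multiples of $(F_PG_P)^2$ of degree $d$ are singular along $W$ and on $S\setminus\{P\}$, and they map onto $\oo_{X,P}/\m_P^2$.\fin
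\end{pf}

For points of high degree we use Poonen's decoupling of the partial derivatives \cite[Lemma 2.6]{poo}, with Proposition \ref{philb} in place of the trivial bound for the Hilbert function. Bounds for Hilbert functions have been used in similar sieves by Slavov \cite{sla} and by Bruce and Erman \cite{be}.

\begin{lem}\label{lhigh}
The probability that $f$ is singular at some closed point of $V$ of degree greater than $m$ is $O(d^Nq^{-m})$.
\end{lem}
\begin{pf}
We can cover $X$ by finitely many affine open sets $X'$, each lying in a standard chart, such that the differentials of $N$ of the affine coordinates $z_1,\dots,z_N$ are a basis of $\Omega_{X'}$. It is enough to work in one of them. Let $\partial_1,\dots,\partial_N$ be the dual derivations. We identify $f$ with a polynomial of degree at most $d$.

Let $\tau=\lfloor(d-1)/p\rfloor$, so that $K\tau\ge m$. A uniformly distributed $f$ is obtained as
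$$
f=f_0+z_1g_1^p+\cdots+z_Ng_N^p+g_{N+1}^p,
$$
where $f_0$ has degree at most $d$, the $g_i$ have degree at most $\tau$, and all are uniform and independent. Then $\partial_if=\partial_if_0+g_i^p$. Define
$$
V_i:=X'\cap V\cap\{\partial_1f=\cdots=\partial_if=0\},\qquad 0\le i\le N.
$$
This variety depends only on $f_0,g_1,\dots,g_i$. It has $O(d^N)$ components by B\'ezout's theorem, since each $\partial_jf$ is a polynomial of degree $O(d)$ divided by a fixed unit of $X'$.

Let $P\in X'\cap V$ be a closed point of degree greater than $m$. By Proposition \ref{philb} we have $h_P(\tau)\ge m$. Thus, $g_i^p$ takes any prescribed value at $P$ with probability at most $q^{-m}$.

Every component of $V_{i-1}$ of positive dimension contains such a point. Hence, given $f_0,g_1,\dots,g_{i-1}$, the probability that $\partial_if$ vanishes identically on one of these components is $O(d^Nq^{-m})$. If this happens for no $i$, then $V_N$ is finite. In that case we choose $g_{N+1}$, and $f$ vanishes at some point of $V_N$ of degree greater than $m$ with probability $O(d^Nq^{-m})$.\fin
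\end{pf}

\noindent{\bf Proof of Theorem \ref{tred}. }Fix a total order on the closed points of $V$ of degree at most $m$. The product $\prod_P(1-\one_P)$ over these points expands as $\sum_S\mu(S)\one_S$. Group the sets with $|S|>m$ according to their shortest initial segment $S'$ with $|S'|>m$. Then $|S'|\le2m$, and the group of $S'$ adds up to
$$
\mu(S')\one_{S'}\prod_{P>\max S'}(1-\one_P).
$$
Therefore,
$$
\Big|\prod_P(1-\one_P)-\sum_{|S|\le m}\mu(S)\one_S\Big|\le\sum_{m<|S|\le2m}\one_S,
$$
where the sums run over rational subsets of $V$. Multiply by the indicator function of the event that $f$ has no singular point on $W$, and take expected values. By Lemmas \ref{lmed} and \ref{lhigh},
$$
\pi_d(X)=\pi_d(W)\sum_{|S|\le m}\mu(S)q^{-s|S|}+O\Big(d^Nq^{-m}+\sum_{|S|>m}q^{-s|S|}\Big).
$$
By (\ref{egen}) the last sum is $O(q^{-m/2})$, and $\pi_d(X)=\pi_d(W)/\zeta_V(s)+O(q^{-Ad})$. Since $\zeta_X=\zeta_W\zeta_V$, we get $\rho_d(X)=\rho_d(W)+O(q^{-Ad})$.

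Let $Y$ be the one-dimensional part of $W$, and $F$ the finite set $W\setminus Y$. By Serre's vanishing theorem, the forms of large degree that are singular along $Y$ map onto $H^0(\oo_{2F}(d))$. Hence $\rho_d(W)=\rho_d(Y)$. Finally, $e\ge A$, so $Y$ contains all curves of $X$ of degree at most $A$.\fin

\section{The contribution of a curve}\label{sectres}
In this section we fix a nonempty curve $C\subseteq X$, with components $C_1,\dots,C_r$ of degrees $e_1,\dots,e_r$. We denote by $\Sigma$ its singular locus, by $I_i$ the ideal sheaf of $C_i$ in $X$, and we put $U_i=C_i\setminus\Sigma$. The subcurves of $C$ form a Boolean lattice.

\begin{defn}
The contribution of $C$ is
$$
\delta_d(C):=\sum_{C'\subseteq C}(-1)^{r-r(C')}\rho_d(C'),
$$
where $C'$ runs over the subcurves of $C$ and $r(C')$ is the number of components of $C'$. We put $\delta_d(\emptyset)=1$.
\end{defn}

By M\"obius inversion,
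\begin{equation}\label{emob}
\rho_d(C)=\sum_{C'\subseteq C}\delta_d(C').
\end{equation}

Our goal is to bound $\delta_d(C)$. Since $d$ is large, we may regard $f$ as a uniformly chosen section of $\oo_X(d)$. We shall use some standard consequences of the Riemann--Roch theorem.

\begin{lem}\label{lrr}
Let $C^+\subseteq X$ be a closed subscheme with support $C$, equal to $C$ outside $\Sigma$. Let $\cg$ be a coherent sheaf on $C^+$, of generic rank $r_i$ on $C_i$. There is a constant $c$ such that, for any line bundle $L$ on $C^+$ with degrees $\ell_i$ on the $C_i$:
\begin{enumerate}
\item $h^0(\cg\otimes L)\le\sum_ir_i\max\{\ell_i,0\}+c$.
\item If $\ell_i\ge c$ whenever $r_i>0$, then $H^1(\cg\otimes L)=0$.
\item If $\ell_i\le-c$ whenever $r_i>0$, all sections of $\cg\otimes L$ have finite support.
\end{enumerate}
\end{lem}
\begin{pf}
Let $\widetilde\oo_i$ be the direct image of the structure sheaf of the normalization of $C_i$. For large $a$ there are morphisms
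$$
\bigoplus_i\widetilde\oo_i(-a)^{r_i}\lra\cg\lra\bigoplus_i\widetilde\oo_i(a)^{r_i}
$$
with kernels and cokernels of finite length. Apply Riemann--Roch on the normalizations, using the first morphism for item 2 and the second one for items 1 and 3.\fin
\end{pf}

At a point $P\in U_i$ we can choose local parameters $z,y_1,\dots,y_{N-1}$ of $X$ with $I_i=(y_1,\dots,y_{N-1})$. Then
\begin{equation}\label{eloc}
\m_P^2+I_i=(z^2)+I_i,\qquad \m_P^2\cap I_i=zI_i+I_i^2.
\end{equation}
Thus, a singular point imposes two conditions along the curve and $N-1$ conditions in the normal directions.

\begin{lem}\label{lind}
Fix $i$, and let $\ii=\prod_{j\ne i}I_j^2\cdot\prod_{P\in\Sigma}\m_P^2$. There is a constant $c_0$ with the following properties, for any rational $n$-set $S\subseteq U_i$.
\begin{enumerate}
\item If $n\le e_id-c_0$, the cokernel of $H^0(\ii(d))\to H^0(\oo_{2S}(d))$ is isomorphic to $H^1\big((\ii/\ii I_i)(d)(-2S)\big)$.
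\item If $n\le e_id/2-c_0$, this cokernel is zero.
\item If $n>e_id+c_0$ and $f$ is singular on $S$, then $f$ is singular along $C_i$.
\end{enumerate}
\end{lem}
\begin{pf}
The ideal $\ii$ is trivial along $U_i$. Let $\kk$ be the kernel of $\ii\to\oo_{2S}$; the cokernel in question is $H^1(\kk(d))$. By (\ref{eloc}), the filtration $\kk\supseteq\kk\cap\ii I_i\supseteq\ii I_i^2$ has successive quotients
$$
(\ii/\ii I_i)(-2S),\qquad(\ii I_i/\ii I_i^2)(-S),
$$
which are sheaves on $C_i$. The sheaf $\ii I_i^2(d)$ has no higher cohomology by Serre's theorem. Items 1 and 2 now follow from Lemma \ref{lrr}.

In item 3 the section $f$ vanishes on $C_i$, because $2n>e_id$. Its class in $(I_i/I_i^2)(d)$ lies in $(I_i/I_i^2)(d)(-S)$, so it has finite support by Lemma \ref{lrr}. Hence $f$ is singular on a dense subset of $C_i$, and the singular locus is closed.\fin
\end{pf}

We take the same integer $c_0$ for all $i$. Any rational set $S\subseteq C$ is distributed among the strata as
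$$
S=S_0\sqcup S_1\sqcup\cdots\sqcup S_r,\qquad S_0\subseteq\Sigma,\quad S_i\subseteq U_i,\quad n_i:=|S_i|.
$$
The following property is what allows us to use the cancellation found in section \ref{secu}.

\begin{prop}\label{pdep}
For $d$ large, independently of $S$, the probability $\ex(\one_S)$ depends only on $S_0$ and on the classes of $S_1,\dots,S_r$ in $\pic(C)$. Moreover,
$$
\ex(\one_S)=O\Big(\prod_{i=1}^rq^{-\varphi(e_id,\,n_i)}\Big),\qquad \varphi(y,n):=\min\{sn,\ (N-1)n+y,\ Ny\}.
$$
\end{prop}
\begin{pf}
Say that an index $i\ge1$ is {\it large} if $2n_i>e_id$, and {\it small} otherwise. Let $S'$ and $S''$ be the unions of the $S_i$ with large and small index, respectively. Let $I'$ be the ideal sheaf of the union of the components with large index. A section that is singular on $S$ vanishes on these components. Thus, it is a section of $\kk(d)$, where $\kk=I'\cap\prod_{P\in S}\m_P^2$.

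Let $\aa$ be the intersection of the ideal of $C$ with $\prod_{P\in\Sigma}\m_P^2$, and let $C^+$ be the subscheme defined by $\aa$. The nilradical of $C^+$ has finite support, so $\pic(C^+)=\pic(C)$. Denote by $\mm$ the image of $I'\cap\prod_{P\in S_0}\m_P^2$ in $I'/I'\aa$. It is a sheaf on $C^+$, of rank $N-1$ on the components with large index and of rank one on the others. Only finitely many sheaves $I'$ and $\mm$ occur as $S$ and $d$ vary.

Put $\kk_1=\kk\cap I'\aa$. By (\ref{eloc}) we have
$$
\kk/\kk_1\simeq\mm(-S'-2S''),\qquad \kk_1/I'\aa^2\simeq(I'\aa/I'\aa^2)(-S''),
$$
and $\kk_1$ has colength $(N-1)|S''|$ in $I'\aa$. The line bundle $\oo(d)(-S'')$ has degree at least $e_id/2$ on every $C_i$. Hence $H^1(\kk_1(d))=0$, by Lemma \ref{lrr} and Serre's theorem. We obtain
$$
h^0(\kk(d))=h^0(I'\aa(d))-(N-1)|S''|+h^0\big(\mm(d)(-S'-2S'')\big).
$$
The classes of the $S_i$ determine the $n_i$, and therefore which indices are large. Since $\log_q\ex(\one_S)=h^0(\kk(d))-h^0(\oo_X(d))$, the first assertion follows.

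For the bound, note that $\oo_X/I'\aa$ has generic length $N$ on the components with large index and length one on the others. Thus,
$$
h^0(\oo_X(d))-h^0(I'\aa(d))=\sum_{i\ \mathrm{large}}Ne_id+\sum_{i\ \mathrm{small}}e_id+O(1).
$$
On the other hand, Lemma \ref{lrr} gives
$$
h^0\big(\mm(d)(-S'-2S'')\big)\le\sum_{i\ \mathrm{large}}(N-1)\max\{e_id-n_i,0\}+\sum_{i\ \mathrm{small}}(e_id-2n_i)+O(1).
$$
So, up to a bounded amount, a small index contributes at least $sn_i$ to $-\log_q\ex(\one_S)$, and a large one at least $\min\{(N-1)n_i+e_id,\,Ne_id\}$.\fin
\end{pf}

We now write $\delta_d(C)$ as a sum over rational sets. Let $\eta_0$ be $\zeta_\Sigma(s)$ times the indicator function of the event that $f$ has no singular point on $\Sigma$. Define $\eta_i$ in the same way for $U_i$. Put $\nu_i^-=e_id/2-c_0$ and $\nu_i^+=e_id+c_0$, and let $\one_{C_i}$ be the indicator function of the event that $f$ is singular along $C_i$. With $S$ running over the rational sets of $U_i$, we define
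$$
b_i:=\sum_{|S|\le\nu_i^+}\mu(S),\qquad \beta_i:=\sum_{|S|>\nu_i^-}\mu(S)q^{-s|S|},
$$
\begin{equation}\label{exi}
\xi_i:=\sum_{\nu_i^-<|S|\le\nu_i^+}\mu(S)\one_S\ -\ b_i\one_{C_i}\ -\ \beta_i.
\end{equation}

\begin{lem}\label{lxi}
$\quad\delta_d(C)=\ex\big(\eta_0\,\prod_{i=1}^r\zeta_{U_i}(s)\,\xi_i\big)$.
\end{lem}
\begin{pf}
For a subcurve $C'$ we have $\rho_d(C')=\ex\big(\eta_0\prod_{C_i\subseteq C'}\eta_i\big)$. Indeed, the zeta function is multiplicative, and the points of $\Sigma\setminus C'$ contribute independent factors of mean one, as at the end of the proof of Theorem \ref{tred}. Therefore,
$$
\delta_d(C)=\ex\Big(\eta_0\prod_{i=1}^r(\eta_i-1)\Big).
$$
By item 3 of Lemma \ref{lind}, either $f$ is singular along $C_i$ or it has at most $\nu_i^+$ singular points on $U_i$. In both cases
$$
\eta_i/\zeta_{U_i}(s)=\sum_{|S|\le\nu_i^+}\mu(S)\one_S-b_i\one_{C_i}.
$$
The factors with index different from $i$ do not change when a section of $\ii(d)$ is added to $f$. By item 2 of Lemma \ref{lind}, for $|S|\le\nu_i^-$ we may then replace $\one_S$ by $q^{-s|S|}$ inside the expected value. Since $1/\zeta_{U_i}(s)=\sum_S\mu(S)q^{-s|S|}$, this turns $\eta_i-1$ into $\zeta_{U_i}(s)\xi_i$. We do this for one index after another.\fin
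\end{pf}

\begin{thm}\label{tcurve}
(1) For any curve $C\subseteq X$,
$$
\delta_d(C)=O\left(d^c\,q^{-(2N+1)\deg(C)\,d/4}\right).
$$
(2) If $\deg C=3$ and $C$ is not a smooth plane cubic, $\delta_d(C)=O\left(d^c\,q^{-3(N+1)d/2}\right)$.

(3) If $\deg C=1$ or $2$, then $\delta_d(C)=0$ for $d$ large.
\end{thm}
\begin{pf}
Expand the product of Lemma \ref{lxi}. The factor $\eta_0$ is a fixed linear combination of the $\one_{S_0}$ with $S_0\subseteq\Sigma$. Also, $\one_{C_i}=\one_{S_i}$ for any fixed rational set $S_i\subseteq U_i$ with more than $\nu_i^+$ points. We choose $S_0$ and, for each $i$, one of the three terms of (\ref{exi}). When the first term is chosen, we also fix $n_i$ and the class $\cl_i$ of $S_i$. There are $O(d^r)$ choices in all.

By Proposition \ref{pdep}, the probability that occurs is constant for each choice. So the sum over the sets $S_i$ of class $\cl_i$ produces just a factor $m_{U_i}(n_i,\cl_i)$. Let $\theta$ be as in Proposition \ref{pclass}, and $y=e_id$. Up to a factor $O(d^c)$, the three possibilities for the index $i$ contribute to the bound, respectively,
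\begin{equation}\label{ethree}
q^{\theta n_i-\varphi(y,n_i)},\qquad q^{\theta y-Ny},\qquad q^{(\theta-s)y/2}.
\end{equation}
For $\nu_i^-<n\le\nu_i^+$ we have $\theta n-\varphi(y,n)=(\theta-N+1)n-y+O(1)$. This decreases with $n$, because $N\ge2$, and its values at $n=y/2$ and $n=y$ are the last two exponents of (\ref{ethree}). Hence, all three quantities are $O(q^{(\theta-s)y/2})$, and
$$
\delta_d(C)=O\left(d^c\,q^{-(s-\theta)\deg(C)\,d/2}\right).
$$
Items 1 and 2 are the cases $\theta=1/2$ and $\theta=0$.

If $\deg C\le2$, Proposition \ref{plow} shows that $m_{U_i}(n_i,\cl_i)=0$ for $n_i>\nu_i^-$, and that $\beta_i=0$. If $U_i$ is complete we also have $b_i=0$. Otherwise $C_i$ meets $\Sigma$, and then $\eta_0\one_{C_i}=0$. So every term of the expansion vanishes.\fin
\end{pf}

\section{The asymptotic expansion and the secondary term}\label{secquatre}
The results of the last two sections combine into the expansion announced in the introduction.

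\begin{thm}\label{texp}
Let $X$ be a smooth projective variety of pure dimension $N\ge2$ over $k$. For every integer $e\ge0$,
$$
\pi_d(X)\,\zeta_X(N+1)=\sum_{C\subseteq X,\ \deg C\le e}\delta_d(C)+O\left(d^c\,q^{-(2N+1)(e+1)d/4}\right).
$$
\end{thm}
\begin{pf}
Apply Theorem \ref{tred} with $A=(2N+1)(e+1)$. By (\ref{emob}), $\rho_d(Y)$ is the sum of $\delta_d(C)$ over the finitely many subcurves of $Y$. These include all curves of $X$ of degree at most $e$, and the others are bounded by Theorem \ref{tcurve}.\fin
\end{pf}

In particular, the convergence is very fast when $X$ has no curves of low degree. It remains to compute the contribution of a smooth plane cubic.

\begin{defn}
Let $E$ be a smooth plane cubic. For $d$ even, let $\epsilon_d(E)$ be the number of rational points killed by $2$ on the Jacobian of $E$. We define
\begin{multline*}
\Delta_d(E):=-\zeta_E(s)\Big(|E(k)|\sum_{n>3d/2}u_{n-1}(E)\,(q^{2n-3d}-1)\,q^{-sn}+\\
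+\epsilon_d(E)\,(q-1)\,u_{3d/2-1}(E)\,q^{-3sd/2}\Big),
\end{multline*}
where the last term is omitted for $d$ odd.
\end{defn}

The series converges because $s\ge3$, and $\Delta_d(E)=O(d\,q^{-(6N+3)d/4})$. It can be summed by means of the identity
\begin{equation}\label{esum}
\sum_{j\ge n}u_{j-1}(E)\,x^j=x^n\,\frac{u_{n-1}(E)-qx\,u_{n-2}(E)}{P_E(x)}.
\end{equation}

\begin{thm}\label{tsec}
Let $X$ be a smooth projective variety of pure dimension $N\ge2$ over $k$. Then,
$$
\pi_d(X)\,\zeta_X(N+1)=1+\sum_E\Delta_d(E)+O\left(d^c\,q^{-3(N+1)d/2}\right),
$$
where $E$ runs over the smooth plane cubics defined over $k$ and contained in $X$.
\end{thm}
\begin{pf}
Take $e=3$ in Theorem \ref{texp}, and note that $2N+1\ge3(N+1)/2$. By Theorem \ref{tcurve}, we only need to compare $\delta_d(E)$ with $\Delta_d(E)$.

For $C=E$ we have $r=1$, $\Sigma=\emptyset$ and $\delta_d(E)=\zeta_E(s)\,\ex(\xi_1)$. In (\ref{exi}) we discard the term $b_1\one_E$, and all sets with $|S|>3d-c_0$, including those in $\beta_1$. By (\ref{ethree}) the error is $O(d^cq^{-3(N-1/2)d})$. This is admissible, since $3(N-1/2)\ge3(N+1)/2$.

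For a rational $n$-set $S\subseteq E$ with $n\le3d-c_0$, item 1 of Lemma \ref{lind} gives
$$
\ex(\one_S)=q^{h(S)-sn},\qquad h(S):=h^1\big(\oo_E(d)(-2S)\big).
$$
Thus, up to an admissible error,
$$
\delta_d(E)=\zeta_E(s)\sum_{|S|\le3d-c_0}\mu(S)\,(q^{h(S)}-1)\,q^{-s|S|}.
$$
We have $h(S)=2n-3d$ if $2n>3d$, and $h(S)=0$ if $2n<3d$. If $2n=3d$, then $h(S)=1$ when $\oo_E(2S)\simeq\oo_E(d)$, and $h(S)=0$ otherwise; the former holds for exactly $\epsilon_d(E)$ classes.

There are $|E(k)|$ classes of each degree $n$, and by Proposition \ref{plow} the signs add up to $-u_{n-1}(E)$ in each of them. We obtain $\Delta_d(E)$, with the series truncated at $n\le3d-c_0$. The tail of the series is $O(d\,q^{-3(N-1/2)d})$.\fin
\end{pf}

\section{Explicit formulas for projective spaces}\label{seccinc}
We check first that the secondary term does not cancel out.

\begin{thm}\label{tsharp}
For every finite field $k$ and every $N\ge2$,
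$$
\limsup_{d\to\infty}\left|\pi_d(\pr{N})-\zeta_{\pr{N}}(N+1)^{-1}\right|^{1/d}=q^{-(6N+3)/4}.
$$
\end{thm}
\begin{p f}
Theorem \ref{tsec} gives the upper bound. For the lower bound we look for an ordinary elliptic curve $E_0$ over $k$ whose Frobenius eigenvalue $\al_0$ does not generate $\Q(\sqrt{-3})$. Every integer $a$ prime to $p$ with $a^2\le4q$ is the trace of an ordinary curve \cite[Thm. 4.1]{wat}, and we need $4q-a^2$ not to be three times a square. If $p=2$ we take $a=1$, since $4q-1\equiv7\pmod 8$. If $p$ is odd, one of $a=1,\,2$ works, because $4q-1=3b^2$ and $4q-4=3b'^2$ would imply $b^2-b'^2=1$ and $q=1$. We embed $E_0$ in $\pr{N}$ as a plane cubic.

Suppose that an eigenvalue $\al$ of an elliptic curve over $k$ satisfies $\al^3=\al_0^3$. As $E_0$ is ordinary, $\al_0^3$ is not rational, so $\Q(\al)=\Q(\al_0)$. This field has no nontrivial cube root of unity; hence $\al=\al_0$.

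Now let $d=2j+1$ and $n=3j+2$. Then,
$$
q^{sn}\sum_E\Delta_d(E)=-\sum_E\zeta_E(s)\,|E(k)|\sum_{i\ge0}u_{n+i-1}(E)\,(q^{2i+1}-1)\,q^{-si}.
$$
As a function of $j$, this is a linear combination of the powers $(\al^3)^j$ with polynomial coefficients, and all the bases have absolute value $q^{3/2}$. Only the cubics with the same zeta function as $E_0$ contribute to the base $\al_0^3$. Each of them adds to its coefficient the same number,
$$
-\zeta_{E_0}(s)\,|E_0(k)|\,\frac{\al_0^2}{\al_0-\overline\al_0}\left(\frac{q}{1-\al_0q^{2-s}}-\frac1{1-\al_0q^{-s}}\right).
$$
This could only vanish for $\al_0=-q^{N}$, which is impossible. A nonzero combination of this kind is not $o(q^{3j/2})$. Therefore $|\sum_E\Delta_d(E)|$ exceeds a positive constant times $q^{-(6N+3)d/4}$ for infinitely many odd $d$, and it dominates the error term of Theorem \ref{tsec}.\fin
\end{pf}

For plane curves the secondary term can be written with modular forms; we display the case of odd degree. Define
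$$
\sigma_j:=\sum_E\frac{u_j(E)}{|\op{Aut}_k(E)|},
$$
where $E$ runs over the $k$-isomorphism classes of elliptic curves. Quadratic twisting shows that $\sigma_j=0$ for $j$ odd. If $q=p$ and $j\ge2$ is even, then $\sigma_j=-1-\op{Tr}_{j+2}$, where $\op{Tr}_\kappa$ is the trace of $T_p$ on the cusp forms of weight $\kappa$ for $\op{SL}_2(\mathbb Z)$ \cite{del}.

\begin{prop}\label{pplane}
Let $X=\pr2$, let $d$ be odd, and put $n=(3d+1)/2$. Then,
\begin{multline*}
\sum_E\Delta_d(E)=-(q-1)\,q^{7-3n}\Big(\sigma_n+(q^2-1-q^{-2})\,\sigma_{n-1}-\\-(q^2+1-q^{-2})\,\sigma_{n-2}+\sigma_{n-3}\Big).
\end{multline*}
\end{prop}
\begin{pf}
Apply (\ref{esum}) with $x=q^{-1}$ and $x=q^{-3}$, noting that $P_E(q^{-1})=|E(k)|/q$:
$$
\Delta_d(E)=-q^{-3n}\,\frac{q^2P_E(q^{-3})(u_{n-1}-u_{n-2})-|E(k)|\,(u_{n-1}-q^{-2}u_{n-2})}{(1-q^{-2})(1-q^{-3})}.
$$
By the recurrence $(\al+\overline\al)u_j=u_{j+1}+qu_{j-1}$, the numerator is equal to
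$$
(1-q^{-1})\left(u_n+(q^2-1-q^{-2})u_{n-1}-(q^2+1-q^{-2})u_{n-2}+u_{n-3}\right).
$$
A curve of genus one over $k$ has a rational point. It has $|E(k)|$ divisor classes of degree three and $|E(k)|\,|\op{Aut}_k(E)|$ automorphisms. Hence, exactly $|\op{PGL}_3(k)|/|\op{Aut}_k(E)|$ cubics of $\pr2$ are isomorphic to $E$. Finally, $|\op{PGL}_3(k)|=q^8(1-q^{-2})(1-q^{-3})$.\fin
\end{pf}

For instance, if $q=p$ and $d\equiv3\pmod4$, we get
$$
\pi_d(\pr2)\,\zeta_{\pr2}(3)=1+(p-1)\,p^{7-3n}\left((p^2-1-p^{-2})\op{Tr}_{n+1}+\op{Tr}_{n-1}\right)+O\left(d^c\,p^{-9d/2}\right).
$$

The same secondary term governs the classification of hypersurfaces up to linear equivalence. The corresponding numbers for $\pr1$ count orbits of rational $d$-sets, and they are computed exactly in \cite{mn}.

\begin{cor}
Let $N\ge2$ and $D=\binom{d+N}{N}$. The number of $\op{PGL}_{N+1}(k)$-orbits of smooth hypersurfaces of degree $d$ of $\pr{N}$, defined over $k$, is
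$$
q^{D-(N+1)^2}\Big(1+\sum_{E\subseteq\pr{N}}\Delta_d(E)+O\left(d^c\,q^{-3(N+1)d/2}\right)\Big).
$$
\end{cor}
\begin{pf}
We use the Cauchy--Frobenius formula. Since $|\op{GL}_{N+1}(k)|=q^{(N+1)^2}/\zeta_{\pr{N}}(s)$, the identity contributes $q^{D-(N+1)^2}\rho_d(\pr{N})$.

Let $\ga$ be a nonscalar matrix, and take a linear form $\ell$ that is not proportional to $\ga(\ell)$. The equation of a hypersurface fixed by $\ga$ is an eigenvector of $\ga$ in $R_d$. Put $j=\lfloor d/2\rfloor$. An eigenvector divisible by $\ell^j$ is also divisible by $\ga(\ell)^j$. Hence, each eigenspace has codimension at least $\dim R_{d-j}-\dim R_{d-2j}\ge d^2/8-N-1$. So the other elements contribute $O(q^{D-d^2/8})$, and Theorem \ref{tsec} ends the proof.\fin
\end{pf}

We close with two questions that our method leaves open. The curve $Y$ of Theorem \ref{tred} depends on the field, and so do all our constants. Thus, we do not obtain convergence in the Hadamard topology of \cite{bdh}, which asks for control over all extensions of $k$ at once. Also, in the plane the curves of degree three that are not smooth contribute at most $d^cq^{-9d/2}$, and the quartics at most $d^cq^{-5d}$. It would be interesting to know whether these terms survive, and which automorphic forms appear in the sum over the quartics.

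\end{document}
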